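\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\F{\mathbb F}\def\C{\mathbb C}\def\E{\mathbb E}\def\Z{\mathbb Z}
\def\A{\mathcal A}\def\oo{\mathcal O}\def\cL{\mathcal L}\def\N{\mathcal N}
\def\cP{\mathcal P}\def\m{\mathfrak m}\def\pp{\mathsf p}\def\eps{\varepsilon}
\def\<{\langle}\def\>{\rangle}

\begin{document}

\title[Central values for spectral curves]
{Central values of zeta functions of spectral curves over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Let $B$ be a smooth projective geometrically connected curve over $\F_q$, let $n\ge2$, and let $\cL$ be a line bundle of degree $d$ on $B$. Sections $a_i\in H^0(B,\cL^i)$ define the spectral curve
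$$C_a:\quad y^n+a_1y^{n-1}+\dots+a_n=0$$
in the total space of $\cL$. For $B=\mathbb P^1$ the $a_i$ are just polynomials of degree at most $id$. If $C_a$ is smooth, the quotient of zeta functions $L_a(u)=Z_{C_a}(u)/Z_B(u)$ is a polynomial. For Galois group $S_n$ it is the Artin $L$-function of the standard representation. We study the central values $L_a(q^{-1/2})$ when $q$, $B$, $n$ are fixed and $d$, hence the genus $g$ of $C_a$, tends to infinity.

There are two standard predictions for such a family. The mean of the central values should grow linearly in $g$ \cite{CFKRS}, and almost all of them should be nonzero \cite{KS}. The second is the function field version of conjectures of Chowla for quadratic fields and of Serre for $S_n$-fields (see \cite{SST2}); over function fields exceptions do occur \cite{Li}. For $n=2$ the mean is known \cite{HR}, \cite{AK}, \cite{Fl}, and so is nonvanishing, first for a large proportion \cite{BF} and recently, in odd characteristic, with density one (Koymans--Pagano--Shusterman and Shen, see \cite{Sh}). Much less is known for nonabelian covers.

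We prove the first prediction for every degree $n$, every finite field and every base curve. The mean of $L_a(q^{-1/2})$ over all smooth $C_a$ is
$$c_1g+c_0+O\big(e^{-cd/\log d}\big),$$
where $c>0$, and $c_1>0$ is an explicit Euler product (Theorem \ref{moment}). We also show that a positive proportion of the $C_a$ are smooth $S_n$-covers with $L_a(q^{-1/2})\ne0$, even if their behaviour at finitely many places is prescribed (Theorem \ref{nonvan}). The characteristic may divide $n!$. We do not obtain density one.

The proof begins with all integral spectral curves, singular ones included. Their zeta functions count twisted Higgs bundles with a section. Poisson summation replaces $\cL$ by a line bundle of negative degree, for which every Higgs field is nilpotent. A nilpotent matrix and a vector have finitely many relative positions, and this forces the mean of the zeta functions to satisfy an exact linear recursion in $d$. Its characteristic roots are indexed by the partitions of $n$, and on the critical circle only $(n)$ and $(1^n)$ contribute to the main term. The singular curves, whose zeta functions can be very large, are then removed with the help of Clifford's theorem. Nonvanishing follows from a one-sided mollifier; no second moment is needed.

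The closest earlier work is that of Shankar, S\"odergren and Templier. In \cite{SST1} they determine the low-lying zeros of the number field analogue of our family, for test functions of small support. In \cite{SST2} they find infinitely many non-Galois cubic fields with nonzero central value. As in \cite{SST2}, we pass to nonmaximal orders and impose an inert place. Ahlquist \cite{Ah1}, \cite{Ah2} studies nonvanishing for $D_4$-quartic and $S_3$-cubic fields through the one-level density. The papers \cite{SST2}, \cite{Ah1}, \cite{Ah2} rely on descriptions of the fields which are special to these degrees. The approach through Hurwitz spaces, introduced in \cite{ELS}, needs large $q$. For cyclic cubic covers a positive proportion is due to David, Florea and Lal\'in \cite{DFL}. We know of no earlier first moment or positive proportion theorem for $S_n$-covers with $n\ge4$ that holds over every finite field.

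The integral in Section 3 is a Lie algebra version of the one of Jacquet and Zagier \cite{JZ}; see also \cite{Ya} and \cite{Ma}. Duality is used to reduce counts of Higgs bundles to nilpotent ones in \cite{MS}. Our mollifier is a variant of those in \cite{Ha}, \cite{RS}, \cite{DFL}.

\section{Notation and background}

We write $p$ for the characteristic, $g_B$ for the genus of $B$, and $F=\F_q(B)$. A place $v$ has completion $F_v$, ring of integers $\oo_v$, a fixed uniformizer $\varpi_v$, and a residue field with $q_v$ elements. We put
$$u_0:=q^{-1/2},\qquad u_v:=u^{\deg v},\qquad \nu:=\tbinom n2,\qquad \Gamma_d:=\{u_0e^z:|z|=1/d\}.$$
The number of partitions of $k$ is $\pp(k)=e^{o(k)}$. Unless stated otherwise, implied constants and the positive constants $C,c$ depend only on $B$ and $n$, and in estimates $d$ is large. We often use $\sum_{\deg v=j}q_v^{-1}=1/j+O(q^{-j/2})$.

\subsection{Spectral curves and weights}
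Fix a place $\infty$, of degree $d_\infty$. We write $\cL=\oo(D)$ with $D=\sum D_vv=D_0+k\infty$, where $k\in\Z$ and $D_0$ belongs to a fixed finite set of effective divisors. Let $\pi:\Sigma\to B$ be the total space of $\cL$, and let $\A_D:=\bigoplus_{i=1}^nH^0(B,\cL^i)$. We have $\pi_*\oo_{C_a}=\bigoplus_{i=0}^{n-1}\cL^{-i}$. So for $d>2g_B$ the curves $C_a$ are geometrically connected, and
$$\dim\A_D=\tbinom{n+1}2d+n(1-g_B),\qquad g=\nu d+n(g_B-1)+1,$$
where $g$ is the arithmetic genus. Let $f_a:=y^n+\sum a_iy^{n-i}\in F[y]$. We denote by $\A_D^{\rm irr}$ the set of $a$ for which $f_a$ is irreducible and separable.

Let $\Omega_v$ be the set of monic polynomials of degree $n$ over $\oo_v$, with its Haar probability measure, and let $\Omega:=\prod_v\Omega_v$. Over $\oo_v$ the curve $C_a$ has the equation $f_{a,v}:=y^n+\sum\varpi_v^{iD_v}a_iy^{n-i}\in\Omega_v$. This gives a map $\A_D\to\Omega$.

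Let $N$ be an effective divisor. A \emph{weight of level $N$} is a function $w:\Omega\to\C$ which depends only on the $f_v$ modulo $\varpi_v^{N_v}$. Its maximum modulus is $\|w\|$. We write $\E$ for the mean over $\Omega$ and $\E_D$ for the mean over $\A_D$. By Riemann--Roch,
\begin{equation}\label{RR}
\E_Dw=\E w\qquad\text{if } d\ge\deg N+2g_B .
\end{equation}
We call $f\in\Omega_v$ \emph{inert} if it is irreducible modulo $\varpi_v$; this has probability at least $1/(2n)$. A weight of level $N\neq0$ is \emph{elliptic} if every point of its support is inert at some $v\ne\infty$ in $N$. On $\A_D$ such a weight is supported in $\A_D^{\rm irr}$.

Put $\sigma_v(f):=1$ if $\oo_v[y]/(f)$ is regular and $\sigma_v(f):=0$ otherwise. This is a weight of level $2v$, and $C_a$ is smooth if and only if all $\sigma_v(f_{a,v})$ equal $1$. The probability that $f$ lies in the square of a given maximal ideal $(\varpi_v,\phi)$ with $\deg\phi=j$ is at most $q_v^{-3j}$. Hence
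\begin{equation}\label{sing}
\E(1-\sigma_v)\le\tfrac43q_v^{-2},\qquad \varrho:=\prod_v\E\sigma_v>0 .
\end{equation}
We write $\E^*$ for $\E$ conditioned on $\sigma_v=1$ for all $v$, and $\E_D^*$ for the mean over the $a$ with $C_a$ smooth.

\begin{lem}\label{div}
Fix a function $\gamma(k)\ge1$ with $\gamma(k)=e^{o(k)}$. If $x$ runs through distinct closed points of $\Sigma$ or of $B$, and the integers $k_x\ge1$ satisfy $\sum k_x\deg x=O(d)$, then $\prod\gamma(k_x)=q^{o(d)}$, uniformly.
\end{lem}
\begin{proof}
Let $\eps>0$. If $\deg x$ is large, then $\gamma(k)\le q^{\eps k\deg x}$ for all $k$. The number of other points is bounded independently of $\cL$, and for them we use $\gamma(k)\ll_\eps q^{\eps k}$.
\end{proof}

\subsection{Zeta functions of singular curves}
For $f\in\Omega_v$ and $R=\oo_v[y]/(f)$ let $Z_v(f,u):=\sum_Iu^{\dim_{\F_q}R/I}$, summed over the ideals of finite index. We put
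$$Z_a(u):=\prod_vZ_v(f_{a,v},u)=\sum_{W\subset C_a}u^{|W|}.$$
Here $W$ runs through the finite closed subschemes, and $|W|:=\dim_{\F_q}H^0(\oo_W)$. For smooth $C_a$ this is the usual zeta function.

Let $a\in\A_D^{\rm irr}$, and let $\widetilde C_a$ be the normalization of $C_a$. For a singular closed point $x$ let $q_x:=q^{\deg x}$, let $\delta_x$ be the length of $\widetilde\oo_x/\oo_x$ over $\oo_x$, and let $h_{x,k}$ be the number of ideals of colength $k$ in $\oo_x$. Then $\sum\delta_x\deg x\le g+n$, and the sum is at most $g$ if $C_a$ is geometrically integral. We have
\begin{equation}\label{fact}
Z_a(u)=Z_{\widetilde C_a}(u)\prod_xP_x(u^{\deg x}),\qquad
P_x(t):=\prod_{\tilde x\mapsto x}\big(1-t^{\deg\tilde x/\deg x}\big)\sum_{k\ge0}h_{x,k}t^k .
\end{equation}
By \cite[Thm.~2.5]{Yu}, $P_x$ is a polynomial of degree $2\delta_x$ with $P_x(t)=(q_xt^2)^{\delta_x}P_x(1/(q_xt))$. There are at most $n$ points $\tilde x$. Therefore
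\begin{gather}
Z_a(u)=(qu^2)^{g-1}Z_a(1/(qu)),\label{FE}\\
|P_x(t)|\le2^{n+1}\sum_{k\le\delta_x}h_{x,k}\,q_x^{-k/2}\qquad\text{for }|t|=q_x^{-1/2}.\label{Px}
\end{gather}
The number of ideals of colength $k$ in $\F_Q[[s,y]]$ is (\cite{ES}; see also \cite{Yu})
\begin{equation}\label{punct}
\sum_{\lambda\vdash k}Q^{\,k-\ell(\lambda)},
\end{equation}
where $\ell(\lambda)$ is the number of parts. In particular $h_{x,k}\le\pp(k)q_x^{k-1}$ for $k\ge1$.

Let $\F_{q^m}$ be the constant field of $\widetilde C_a$, so that $m\mid n$. Then $(1-u^m)(1-q^mu^m)Z_a(u)$ is a polynomial of degree $O(d)$. Any polynomial $P$ satisfies $|P(u)|\le\max(1,|u|/u_0)^{\deg P}\max_{|u'|=u_0}|P(u')|$. It follows that
\begin{equation}\label{circle}
\max_{u\in\Gamma_d}|Z_a(u)|\ll\max_{|u|=u_0}|Z_a(u)| .
\end{equation}
With \eqref{Px} and Weil's Riemann hypothesis it also follows that, for all $d>2g_B$,
\begin{equation}\label{crude}
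|Z_a(u)|\le q^{Cd}\qquad\text{if } q^{-2/3}\le|u|\le q^{-1/3}.
\end{equation}

\subsection{Consequences of the Riemann hypothesis}
For an integer $X\ge2$ put $b_k:=e^{-k/X}(1-k/X)$ if $k<X$, and $b_k:=0$ otherwise. Then $0\le1-b_k\le2k/X$. We need the following form of Soundararajan's inequality \cite{So} (compare \cite{DFL}).

\begin{lem}\label{sound}
If $|z|=1$, then $\log|1-z|\le\frac1X-\sum_{k\ge1}\frac{b_k}k\Re z^k$.
\end{lem}
\begin{proof}
Put $r=e^{-1/X}$ and $\zeta=rz$. For $0\le t\le1$ we have $|1-t\zeta|^2=(1-tr)^2+tr|1-z|^2$. This gives $\log|1-z|\le\log|1-\zeta|+\frac1{2X}$ and $|1-t\zeta|^2\ge t|1-\zeta|^2$. Comparing power series,
$$\log(1-\zeta)+\sum_{k<X}\Big(\frac1k-\frac1X\Big)\zeta^k=-\frac1X\,\frac\zeta{1-\zeta}+\frac1X\int_0^1\frac{(t\zeta)^{X+1}}{(1-t\zeta)^2}\frac{dt}t .$$
The real part of the right side is at most
$$\frac1{2X}-\frac{1-r^2}{2X|1-\zeta|^2}+\frac{r^{X+1}}{X^2|1-\zeta|^2}\le\frac1{2X},$$
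because $\sinh(1/X)\ge1/X$.
\end{proof}

For $f\in\Omega_v$ let $1+\chi_{v,m}(f)$ be the number of distinct roots of the reduction of $f$ in $\F_{q_v^m}$. Then $|\chi_{v,m}|\le n$ and $\E\chi_{v,1}=0$. We put
$$L_v(u):=\exp\sum_{m\ge1}\frac{\chi_{v,m}}mu_v^m,\qquad
U_v:=\sum_{m\ge1}b_{m\deg v}\frac{\chi_{v,m}}m\,q_v^{-m/2},\qquad U:=\sum_{\deg v<X}U_v .$$
The function $U_v$ is a weight of level $v$ with $\|U_v\|\ll q_v^{-1/2}$ and $\E U_v\ll q_v^{-1}$. Where $\sigma_v=1$ we have $L_v=(1-u_v)Z_v$.

Let $C_a$ be smooth. By Weil's theorem, $L_a(u)=\prod_vL_v(u)=\prod_{j=1}^{2g-2g_B}(1-z_ju/u_0)$ with $|z_j|=1$. This real polynomial has no zero in $[0,u_0)$. Lemma \ref{sound} gives
\begin{equation}\label{major}
0\le L_a(u_0)\le\exp\big(U(a)+2g/X\big).
\end{equation}
Taking $X=\lfloor\log_qd\rfloor$ we obtain the first of the bounds
\begin{equation}\label{lind}
L_a(u_0)\le e^{Cd/\log d},\qquad \max_{|u|=u_0}|Z_{\widetilde C_a}(u)|\le e^{Cd/\log d}.
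\end{equation}
The second holds for all $a\in\A_D^{\rm irr}$. It follows in the same way from Lemma \ref{sound} and $\#\widetilde C_a(\F_{q^k})\ll q^k$.

\section{Nilpotent pairs and a summation formula}

In this section we compute the mean of $wZ_a$ over all of $\A_D$, for an elliptic weight $w$. For a partition $\lambda$ of $n$, with conjugate $\lambda'$, let $r(\lambda):=\sum_i\binom{\lambda_i}2$ be the number of pairs of boxes lying in the same row. Then $r(\lambda)+r(\lambda')\le\nu$, with equality only for $(n)$ and $(1^n)$.

\subsection{Distributions on nilpotent pairs}
Let $K=F_\infty$, $Q=q_\infty$, $\varpi=\varpi_\infty$, $G=GL_n(K)$ and $V=K^n$. Let $\N\subset M_n(K)$ be the set of nilpotent matrices. For $\Psi\in C_c^\infty(\N\times V)$ and $h\in G$ put
$$\Psi^h(Y,\xi):=\Psi(h^{-1}Yh,h^{-1}\xi),\qquad(\tau\Psi)(Y,\xi):=\Psi(\varpi^{-1}Y,\xi).$$

\begin{prop}\label{local}
Let $t\in\C$ be such that no $t^k$ with $k\ge1$ is real, and put $\omega(h):=t^{\operatorname{val}\det h}$. Let $J$ be a linear form on $C_c^\infty(\N\times V)$ with $J(\Psi^h)=\omega(h)J(\Psi)$. Then
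$$J\circ\prod_{\lambda\vdash n}\big(\tau-Q^{r(\lambda)-\nu}\,t^{r(\lambda)-r(\lambda')}\big)=0 .$$
\end{prop}
\begin{proof}
The orbits are known (\cite{AH}, \cite{Tr}, \cite{BB}); we derive what we need. Given $(Y,\xi)$, split $V$ into cyclic $K[Y]$-modules $V_i$ of dimensions $l_i$. We choose generators $e_i$ such that each component $\xi_i$ of $\xi$ is $0$ or $Y^{\beta_i}e_i$ with $0\le\beta_i<l_i$. Thus there are finitely many orbits. We grade $V$ so that $Y$ has degree $1$ and $\xi$ has degree $0$. Let $h_0$ act by $\varpi^k$ in degree $k$. Then $h_0^{-1}Yh_0=\varpi^{-1}Y$ and $h_0\xi=\xi$, so $\tau$ preserves every orbit.

Let $H$ be the stabilizer of $(Y,\xi)$. The orbit is locally closed and homeomorphic to $H\backslash G$. Up to a scalar it carries at most one $\omega$-equivariant distribution, and a nonzero one exists only if $\omega|_H$ is a modulus character, hence positive \cite[\S1]{BZ}. Suppose that it carries one.

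If some $\xi_i$ were $0$, then $H$ would contain multiplication by $\varpi$ on $V_i$, on which $\omega$ is not real. So all $\xi_i$ are nonzero. Write $l_i=\alpha_i+\beta_i+1$; then $V_i$ has degrees $-\beta_i,\dots,\alpha_i$. Suppose that $\beta_i\le\beta_j$ and $\alpha_i\ge\alpha_j$ for some $i\ne j$. Then $e_i\mapsto Y^{\beta_j-\beta_i}e_j$ defines a homomorphism $V_i\to V_j$ sending $\xi_i$ to $\xi_j$. Replacing $V_i$ by its graph makes $\xi_j$ zero, which is excluded. After reordering we therefore have $\alpha_1>\alpha_2>\cdots$ and $\beta_1>\beta_2>\cdots$. These are the Frobenius coordinates of a partition $\lambda$ of $n$, which determines the orbit. The degrees of $V$ are the contents of the boxes of $\lambda$, so $\omega(h_0)=t^{r(\lambda)-r(\lambda')}$.

The space $\operatorname{End}_{K[Y]}V_i$ has a basis of degrees $0,\dots,l_i-1$. For $i<j$ the spaces $\operatorname{Hom}_{K[Y]}(V_i,V_j)$ and $\operatorname{Hom}_{K[Y]}(V_j,V_i)$ have bases of degrees
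$$\beta_i-\beta_j,\dots,\beta_i+\alpha_j\qquad\text{and}\qquad\alpha_i-\alpha_j,\dots,\alpha_i+\beta_j .$$
These degrees are positive and add up to $l_j(l_i-1)$. Evaluation at $\xi$ maps $\operatorname{End}_{K[Y]}V$ onto $V_{\ge0}$ and is injective in degree $0$. So its kernel $\mathfrak h$ lies in positive degrees, and $H=1+\mathfrak h$ is unipotent. The sum of the degrees of $\mathfrak h$ is
$$\sum_i\binom{l_i}2+\sum_{i<j}l_j(l_i-1)-\sum_i\binom{\alpha_i+1}2
=\nu-\sum_j\Big((j-1)l_j+\binom{\alpha_j+1}2\Big)=\nu-r(\lambda).$$
The distribution is $\Psi\mapsto\int_{H\backslash G}\Psi(h^{-1}Yh,h^{-1}\xi)\,\omega(h)^{-1}dh$. As $h_0$ normalizes $H$, we can substitute $h\mapsto h_0^{-1}h$. This shows that $\tau$ multiplies the distribution by
$$\omega(h_0)\,\big|\det(\operatorname{Ad}h_0|\mathfrak h)\big|=Q^{r(\lambda)-\nu}t^{r(\lambda)-r(\lambda')}=:\epsilon_\lambda .$$

If $J\ne0$, take an orbit which is open in the support of $J$. It corresponds to some $\lambda$. The form $J\circ(\tau-\epsilon_\lambda)$ is again equivariant, and its support lies in the support of $J$ with this orbit removed. The claim follows by iteration.
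\end{proof}

\subsection{The recursion}
For a partition $\lambda$ of $n$ we put
$$\rho_\lambda(u):=q^{r(\lambda)}u^{\nu+r(\lambda)-r(\lambda')}.$$
Thus $\rho_{(1^n)}=1$ and $\rho_{(n)}=(qu^2)^\nu$. For every other $\lambda$ the exponent of $u$ lies strictly between $0$ and $2\nu$, and $|\rho_\lambda(u)|\le q^{-1/2}$ for $|u|=u_0$.

\begin{thm}\label{rec}
Let $w$ be an elliptic weight of level $N$, and let $\deg D\ge\deg N+2g_B$. Then the sequence of rational functions $A_k:=\E_{D+k\infty}[wZ_a(u)]$, $k\ge0$, is annihilated by
$$\prod_{\lambda\vdash n}\big(T-\rho_\lambda(u)^{d_\infty}\big),\qquad\text{where }(TA)_k:=A_{k+1}.$$
\end{thm}
\begin{proof}
By linearity we can assume that $w=\prod_vw_v$ is the characteristic function of one class modulo $N$, which is inert at some $v_0\ne\infty$. It is enough to treat those $u$ with $|u|<1/q$ which have no real power. Let $\mathbb A$ be the adele ring of $F$. The character $\omega(h):=\prod_vu_v^{\operatorname{val}_v\det h}$ of $GL_n(\mathbb A)$ is trivial on $GL_n(F)$. We give each $GL_n(\oo_v)$ volume $1$.

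For $\theta\in M_n(F_v)$ let $\phi_v(\theta)$ be the value of $w_v$ on the characteristic polynomial of $\varpi_v^{D_v}\theta$ if this matrix is integral, and $0$ otherwise. Let $\Phi_v$ be the characteristic function of $\oo_v^n$. For arbitrary $\phi'\in C_c^\infty(M_n(K))$ and $\Phi'\in C_c^\infty(V)$ put $\phi:=\phi'\prod_{v\ne\infty}\phi_v$, $\Phi:=\Phi'\prod_{v\ne\infty}\Phi_v$ and
$$I(\phi',\Phi'):=\int_{GL_n(F)\backslash GL_n(\mathbb A)}\ \sum_{\theta\in M_n(F)}\phi(h^{-1}\theta h)\sum_{0\ne\xi\in F^n}\Phi(h^{-1}\xi)\ \omega(h)^{-1}dh .$$

\emph{Unfolding.} Only finitely many characteristic polynomials $f$ occur. Because of $v_0$ they are irreducible and separable. So every $\xi\ne0$ is cyclic, and $GL_n(F)$ acts simply transitively on the pairs $(\theta,\xi)$ with given $f$. We take the pair for which $\xi,\theta\xi,\dots,\theta^{n-1}\xi$ is the standard basis. Then $I$ becomes a finite sum of products of local integrals.

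The local integral for $\phi_v,\Phi_v$ vanishes unless the characteristic polynomial $f_v$ of $\varpi_v^{D_v}\theta$ lies in $\Omega_v$. In that case put $R=\oo_v[\varpi_v^{D_v}\theta]$. The integral is a sum over the $R$-stable lattices $M=h\oo_v^n$ containing $R\xi$, and $\operatorname{val}_v\det h=\nu D_v-\operatorname{length}_{\oo_v}(M/R\xi)$. As $R$ is Gorenstein, $R$-duality matches these lattices with the ideals of the same colength. So the local integral is $w_v(f_v)u_v^{-\nu D_v}Z_v(f_v,u)$ (compare \cite[\S4]{Yu}).

The functions $|\phi'|$ and $|\Phi'|$ are bounded by multiples of the characteristic functions of $\varpi^{-j}M_n(\oo_\infty)$ and $\varpi^{-j}\oo_\infty^n$ for large $j$. Hence the same computation shows that $I(\phi',\Phi')$ always converges absolutely. For $\phi_k(\theta):=\phi_\infty(\varpi^k\theta)$ it gives
\begin{equation}\label{unfold}
I(\phi_k,\Phi_\infty)=u^{-\nu(\deg D+kd_\infty)}\cdot\#\A_{D+k\infty}\cdot A_k .
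\end{equation}

\emph{Poisson summation.} Choose a nonzero differential on $B$, with divisor $K_B$. Together with the trace form it defines a Fourier transform on $M_n(\mathbb A)$, which commutes with conjugation. With self-dual measures,
$$\sum_{\theta\in M_n(F)}\phi(h^{-1}\theta h)=\sum_{Y\in M_n(F)}\hat\phi(h^{-1}Yh).$$
The divisor $E:=K_B+N-D$ has negative degree. Since $\phi_v$ is invariant under translation by $\varpi_v^{N_v-D_v}M_n(\oo_v)$, the function $\hat\phi_v$ is supported in $\varpi_v^{-E_v}M_n(\oo_v)$. Let $\mathcal U$ be the set of $Y\in M_n(K)$ for which $\varpi^{E_\infty}Y$ has integral characteristic polynomial. It is open, it contains $\N$, and it is stable under conjugation and under multiplication by $\varpi$.

Assume that $\hat\phi'$ is supported in $\mathcal U$. If $Y\in M_n(F)$ contributes to the dual sum, then the $i$-th coefficient of its characteristic polynomial lies in $H^0(B,\oo(iE))=0$, so $Y$ is nilpotent. Thus $I(\phi',\Phi')=0$ if $\hat\phi'$ vanishes on $\N$. Consequently the linear form $\hat\phi'\otimes\Phi'\mapsto I(\phi',\Phi')$ on $C_c^\infty(\mathcal U\times V)$ factors through a form $J$ on $C_c^\infty(\N\times V)$. This form satisfies the hypothesis of Proposition \ref{local} with $t=u^{d_\infty}$.

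We have $\hat\phi_k(Y)=Q^{n^2k}\hat\phi_\infty(\varpi^{-k}Y)$, which is supported in $\mathcal U$. So $I(\phi_k,\Phi_\infty)=Q^{n^2k}J(\tau^k\Psi)$, where $\Psi$ is the restriction of $\hat\phi_\infty\otimes\Phi_\infty$. By \eqref{unfold} and $n^2-\binom{n+1}2=\nu$, the sequence $A_k$ is a constant multiple of $(Qt)^{\nu k}J(\tau^k\Psi)$. Finally $(Qt)^\nu\epsilon_\lambda=\rho_\lambda(u)^{d_\infty}$.
\end{proof}

\subsection{The main terms}

\begin{lem}\label{mean}
$\E Z_v(u)=\prod_{i=1}^n(1-u_v^i)^{-1}$.
\end{lem}
\begin{proof}
Let $I\subset\oo_v[y]$ be an ideal of finite colength $k$ which contains a monic polynomial of degree $n$. It contains a random $f\in\Omega_v$ with probability $q_v^{-k}$. Let $\varpi_v^{m_j}$ generate the ideal of leading coefficients of $I$ in degree $j$. Then $m_0\ge\dots\ge m_n=0$ and $\sum m_j=k$. It suffices to show that each such sequence occurs for exactly $q_v^k$ ideals.

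Let $M_j$ be the set of elements of $I$ of degree less than $j$. To give $I$ is to give $M_1=\varpi_v^{m_0}\oo_v$ and $M_{j+1}=M_j\oplus\oo_vp_j$ for $1\le j\le n$. Here $p_0=\varpi_v^{m_0}$, and $p_j=\varpi_v^{m_j}y^j+\cdots$ is subject to
$$p_j\in\varpi_v^{m_j-m_{j-1}}(yp_{j-1}+M_j).$$
By induction $M_j\subset\varpi_v^{m_{j-1}}\oo_v[y]$, since every element on the right then lies in $\varpi_v^{m_j}\oo_v[y]$. Hence there are $q_v^{j(m_{j-1}-m_j)}$ choices for $p_j$ modulo $M_j$. The product of these numbers is $q_v^k$.
\end{proof}

Every coefficient of the power series $\prod_vZ_v(u)$ is a weight. So we can define $M_w(u):=\E[w\prod_vZ_v(u)]\in\C[[u]]$.

\begin{prop}\label{all}
Let $w$ be an elliptic weight of level $N$. Then $M_w$ is a rational function, and for $d\ge\deg N+2g_B$ and $u\in\Gamma_d$ we have
$$\E_D[wZ_a(u)]=M_w(u)+(qu^2)^{g-1}M_w(1/(qu))+O\big(\|w\|\,d\,q^{-d/4+C_0\deg N}\big),$$
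where $C_0$ depends only on $B$ and $n$.
\end{prop}
\begin{proof}
Write $D=D'+k\infty$ with $0\le\deg D'-\deg N-2g_B<d_\infty$. Let $A_j$ be the sequence of Theorem \ref{rec} for $D'$, and let $g_j$ be the genus belonging to $D'+j\infty$. The roots for $(1^n)$ and $(n)$ are simple. So over $\C(u)$ there is a unique decomposition
$$A_j=\alpha(u)+(qu^2)^{g_j-1}\beta(u)+R_j(u),$$
in which $(R_j)$ is annihilated by the product $\Pi(T)$ of the factors for the other $\lambda$. All roots other than $1$ are divisible by $u$. Hence $\alpha$ is the $u$-adic limit of the $A_j$, which is $M_w$ by \eqref{RR}. We have $(qu^2)^\nu\rho_\lambda(1/(qu))=\rho_{\lambda'}(u)$. So \eqref{FE} and uniqueness give $\beta(u)=\alpha(1/(qu))$.

On $\Gamma_d$ we have $|\rho_{(n)}|\asymp1$ and $|1-\rho_{(n)}^{d_\infty}|\gg1/d$, and the roots of $\Pi$ have modulus at most $q^{-d_\infty/3}$. By \eqref{crude}, $A_j\ll\|w\|q^{C\deg N}$ for $j\le\pp(n)$. Applying $(T-\rho_{(n)}^{d_\infty})\Pi(T)$ and $(T-1)\Pi(T)$ isolates the first two terms of the decomposition. So these terms, and hence also the $R_j$, are $O(\|w\|dq^{C\deg N})$ for $j\le\pp(n)$. The recursion $\Pi(T)R=0$ now gives $R_k\ll\|w\|dq^{C\deg N-kd_\infty/4}$.
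\end{proof}

\section{Passage to smooth curves}

We now remove the singular curves from Proposition \ref{all}. Let $s(a)\le\infty$ be the sum of the degrees of the places over which $C_a$ is singular, and put $\kappa_0:=1/(5p)$.

\subsection{Curves with many singularities}

\begin{lem}\label{tail}
Fix $0<\kappa\le\kappa_0$. The proportion of $a\in\A_D$ with $s(a)>\kappa d$ is at most $q^{-\kappa d+o(d)}$.
\end{lem}
\begin{proof}
If all singular places have degree at most $\kappa d$, then some of them form a reduced divisor $R$ with $\kappa d<\deg R\le2\kappa d$. For given $R$ this has probability at most $q^{-2\deg R+o(d)}$, by \eqref{RR}, \eqref{sing} and Lemma \ref{div}. There are $O(q^j)$ effective divisors of degree $j$, so this case is settled.

For places of degree greater than $\kappa d$, which we call large, we use Poonen's method \cite{Po}. Choose $t\in F$, regular outside $\infty$, with $dt\ne0$. Let $B^\circ\subset B$ be a fixed affine open set which avoids $\infty$, the supports of all $D_0$ and the zeros of $dt$. It contains all large places. Let $H:=H^0(B,\oo(j\infty))$ with $j=\lfloor d/(2pd_\infty)\rfloor$. For independent uniform $a\in\A_D$ and $\alpha,\beta,\gamma\in H$, the polynomial
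$$f:=f_a+\gamma^py+\beta^pt+\alpha^p$$
is again uniform in our family, and $\partial_yf=\partial_yf_a+\gamma^p$, $\partial_tf=\partial_tf_a+\beta^p$.

Let $k'$ be an extension of $F$, or of the residue field of a large place. By Riemann--Roch, the $p$-th power of a random element of $H$ takes any given value in $k'$ with probability $O(q^{-\kappa d})$. In a fixed affine embedding of $B^\circ\times\mathbb A^1$, the functions $f$, $\partial_yf$, $\partial_tf$ are given by polynomials of degree $O(d)$.

We fix $a$ and choose $\gamma,\beta,\alpha$ in this order. Up to probability $O(q^{-\kappa d})$ we have $\partial_yf\ne0$, and then the curve $\partial_yf=0$ has $O(d)$ components. Up to probability $O(dq^{-\kappa d})$, the function $\partial_tf$ is not identically zero on any component that dominates $B$ or lies over a large place. By B\'ezout's theorem $\partial_yf=\partial_tf=0$ then has $O(d^2)$ closed points over large places. The probability that $f$ vanishes at one of them is $O(d^2q^{-\kappa d})$.
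\end{proof}

We need this estimate with each curve weighted by its zeta function.

\begin{prop}\label{wtail}
Fix $0<\kappa\le\kappa_0$. For $u\in\Gamma_d$ we have
$$\frac1{\#\A_D}\sum_{a\in\A_D^{\rm irr},\ s(a)>\kappa d}|Z_a(u)|\le q^{-\kappa d/8+o(d)} .$$
\end{prop}
\begin{proof}
By \eqref{fact}, \eqref{Px}, \eqref{circle}, \eqref{lind} and Lemma \ref{div},
\begin{equation}\label{Za}
|Z_a(u)|\le q^{o(d)}\prod_x\sum_{k\le\delta_x}h_{x,k}q_x^{-k/2}\le q^{g/2+o(d)} .
\end{equation}
Suppose that $C_a$ is not geometrically integral. Then $f_a$ is the norm of a monic polynomial of degree $n/m$ with coefficients in the spaces $H^0(\cL^i)\otimes\F_{q^m}$, for some $m\ge2$. There are $O(q^{(n^2/4+n/2)d})$ such $a$. By \eqref{Za} they contribute at most $q^{-nd/4+o(d)}$. From now on let $C_a$ be geometrically integral.

\emph{Double points.} At a point of multiplicity $2$ there is a rational direction which is not tangent. So the completed local ring is $\F_{q_x}[[s]][y]/(\phi)$ with $\phi$ monic of degree $2$. An ideal of colength $k$ has a basis $s^{i+j}$, $s^i(y-c)$, where $2i+j=k$ and $c$ is a root of $\phi$ modulo $s^j$. If there is a root, then $\phi\equiv(y-c')(y-c'')$ modulo $s^j$, and every root is congruent to $c'$ or $c''$ modulo $s^{\lceil j/2\rceil}$. Hence $h_{x,k}\le2(k+1)q_x^{k/2}$. By Lemma \ref{div} the double points contribute a factor $q^{o(d)}$ to \eqref{Za}.

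At any singular point the terms with $k\le2$ in \eqref{Za} are bounded. Therefore
\begin{equation}\label{ZW}
|Z_a(u)|\le q^{o(d)}\sum_{W\in\mathcal W(a)}q^{-|W|/2}.
\end{equation}
Here $\mathcal W(a)$ is the set of finite subschemes of $C_a$, the empty one included, which are supported at points $x$ of multiplicity at least $3$ and have local lengths $3\le k_x\le\delta_x$. In particular $|W|\le g$.

\emph{Small $W$.} By \eqref{punct} the sum of $q^{-3|W|}$ over all finite subschemes of $\Sigma$ is bounded. So there are $O(q^{3\kappa d/4})$ subschemes with $|W|\le\kappa d/4$. By Lemma \ref{tail} they contribute at most $q^{-\kappa d/4+o(d)}$.

\emph{Large $W$.} Let $W\subset\Sigma$ have all local lengths at least $3$. Define $W'\supset W$ by replacing the ideal $I$ of $W$ at each point of its support by $I\cap\m^3$, where $\m$ is the maximal ideal of $\Sigma$. The ideal $I+\m^3$ has colength at least $3$, with equality if $I\not\subset\m^2$. So a local length $k$ is replaced by $k'$ with $k\le k'\le k+3$, and $k'=k+3$ if $I\not\subset\m^2$. If $W\in\mathcal W(a)$, then $W'\subset C_a$ and $|W'|\le2g\le n^2d$.

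Fix $W$ and one $a$ with $W\in\mathcal W(a)$. We have $H^0(C_a,\pi^*\cL^n)=\A_D$. So the $a'$ with $W'\subset C_{a'}$ form a coset of $H^0(C_a,\mathcal F)$, where $\mathcal F:=\mathcal I_{W'/C_a}\otimes\pi^*\cL^n$. Moreover $h^0(\mathcal F)-h^1(\mathcal F)=\dim\A_D-|W'|$. If $h^0$ and $h^1$ are both positive, we argue as in Clifford's theorem. The pairing
$$H^0(\mathcal F)\times\operatorname{Hom}(\mathcal F,\omega_{C_a})\to H^0(\omega_{C_a})$$
has no zero divisors over $\overline\F_q$, so $h^0+h^1\le g+1$ by Hopf's lemma \cite[Ch.~III]{ACGH}. This gives $2h^0\le n^2d+2-|W'|$, which is also true if $h^0=0$. Including the case $h^1=0$, we find that the proportion of $a$ with $W\in\mathcal W(a)$ is
$$\ll q^{-|W'|}+q^{-nd/2-|W'|/2}.$$
Hence the $W$ with $|W|>\kappa d/4$ contribute at most $q^{-\kappa d/8+o(d)}S$, where
$$S:=\sum_{|W|\le g}q^{-(|W|+|W'|)/2},$$
the sum being over the $W\subset\Sigma$ with all local lengths at least $3$.

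It remains to show that $S\le q^{o(d)}$. At a point $x$ there are $(q_x+1)q_x^{k-2}$ ideals $I\not\subset\m^2$ of colength $k$. By \eqref{punct} there are at most $\pp(k)q_x^{k-2}$ others. So the sum of $q_x^{-(k+k')/2}$ over all ideals of colength $k\ge3$ is at most $(\pp(k)+2)q_x^{-2}$. For every $\eps>0$ we obtain
$$S\le q^{\eps g}\prod_{x\in\Sigma}\Big(1+q_x^{-2}\sum_{k\ge3}(\pp(k)+2)q_x^{-\eps k}\Big)\ll_\eps q^{\eps g},$$
because $\Sigma$ has $O(q^{2j})$ closed points of degree $j$.
\end{proof}

\subsection{The weighted first moment}
We put $\Lambda_v(u):=\E^*L_v(u)$.

\begin{lem}\label{euler}
For $|u|\le q^{-2/5}$ we have $\E[(1-\sigma_v)Z_v(|u|)]\ll q_v^{-6/5}$ and $(1-u_v^2)\Lambda_v(u)=1+O(q_v^{-6/5})$.
\end{lem}
\begin{proof}
The ring $\oo_v[y]/(f)$ has $O(1)$ ideals of colength at most $1$ and $O(q_v)$ ideals of colength $2$. So by \eqref{sing} the coefficient of $u_v^k$ in $\E[(1-\sigma_v)Z_v]$ is $O(q_v^{-2})$ for $k\le1$ and $O(q_v^{-1})$ for $k=2$. For all $k$ it lies between $0$ and $(k+1)^n$, by Lemma \ref{mean}. This proves the first claim. The second follows from the first and Lemma \ref{mean}, because $\Lambda_v=(1-u_v)\E[\sigma_vZ_v]/\E\sigma_v$.
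\end{proof}

Thus $\Lambda(u):=\prod_v\Lambda_v(u)=Z_B(u^2)\prod_v(1-u_v^2)\Lambda_v(u)$ is meromorphic for $|u|<q^{-2/5}$. All $\Lambda_v(u_0)$ are positive, and there is a neighbourhood of $u_0$ on which no $\Lambda_v$ vanishes. The function $\mathcal G(z):=-2z\Lambda(u_0e^z)$ is holomorphic near $0$. With $h_B$ the class number of $B$, we put
\begin{equation}\label{c1}
c_1:=\mathcal G(0)=\frac{h_B\,q^{1-g_B}}{q-1}\prod_v\big(1-q_v^{-1}\big)\Lambda_v(u_0)>0,\qquad c_0:=-c_1g_B-\mathcal G'(0).
\end{equation}
For a weight $w$ of level $N$ let
$$\<w\>_u:=\E^*\Big[w\prod_{v\in N}\frac{L_v(u)}{\Lambda_v(u)}\Big],\qquad\<w\>:=\<w\>_{u_0},\qquad\<w\>':=u\frac d{du}\<w\>_u\Big|_{u=u_0}.$$
These expressions are linear in $w$ and do not change if $N$ is enlarged. Note that $\<\cdot\>$ is the mean for a product probability measure on $\Omega$.

\begin{thm}\label{twisted}
There is an $\eta>0$ such that for every elliptic weight $w$ of level $N$ with $\deg N\le\eta d$,
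$$\E_D^*[wL_a(u_0)]=(c_1g+c_0)\<w\>-c_1\<w\>'+O\big(\|w\|q^{-\eta d}\big).$$
\end{thm}
\begin{proof}
We can assume that $\|w\|=1$. Fix $0<\kappa\le\kappa_0/2$ with $(1+3C_0)\kappa\le1/8$, and put $\eta:=\kappa/9$. For a reduced effective divisor $R$ put $\eps_R:=\prod_{v\in R}(\sigma_v-1)$. If $s(a)\le\kappa d$, then $\sum_{\deg R\le\kappa d}\eps_R(a)$ is $1$ for smooth $C_a$ and $0$ otherwise. The modulus of this sum is at most $q^{o(d)}$ if $s(a)\le g+n$, by Lemma \ref{div}, and it is always $O(q^{\kappa d})$.

By \eqref{RR}, \eqref{sing} and Lemma \ref{tail}, used for $\kappa$ and for $2\kappa$, the proportion of smooth curves is therefore $\varrho+O(q^{-\kappa d/2})$. Let $u\in\Gamma_d$. On the support of $w$ we have $s(a)\le g+n$, so Proposition \ref{wtail} gives
$$\E_D\Big[wZ_a(u)\prod_v\sigma_v\Big]=\sum_{\deg R\le\kappa d}\E_D[w\eps_RZ_a(u)]+O\big(q^{-\kappa d/8+o(d)}\big).$$
The weight $w\eps_R$ is elliptic of level $N+2R$. We apply Proposition \ref{all} to it; the errors add up to $O(dq^{-d/8})$. By Lemma \ref{mean},
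$$M_{w\eps_R}(u)=\prod_{i=1}^nZ_B(u^i)\cdot\E\Big[w\eps_R\prod_{v\in N+R}\frac{Z_v(u)}{\E Z_v(u)}\Big]$$
as meromorphic functions for $|u|<q^{-2/5}$. On $\Gamma_d$ the first factor is $O(d)$. By Lemmas \ref{euler} and \ref{div}, the second has modulus at most $q^{o(d)}\prod_{v\in R}Cq_v^{-6/5}$. So the sum can be extended to all $R$ at the cost of an error $q^{-\kappa d/6+o(d)}$, and
$$\sum_RM_{w\eps_R}(u)=\varrho\,Z_B(u)\Lambda(u)\<w\>_u .$$
The same holds at $1/(qu)$, which also lies on $\Gamma_d$.

We divide by the proportion of smooth curves and by $Z_B(u)=(qu^2)^{g_B-1}Z_B(1/(qu))$, whose modulus on $\Gamma_d$ is $\gg d^{-2g_B}$. With $\mathcal G_w(z):=\mathcal G(z)\<w\>_{u_0e^z}$ this gives
$$\E_D^*[wL_a(u_0e^z)]=\frac{e^{2(g-g_B)z}\mathcal G_w(-z)-\mathcal G_w(z)}{2z}+O(q^{-\eta d})\qquad\text{for }|z|=1/d .$$
The left side and the fraction are holomorphic for $|z|\le1/d$. By the maximum principle the estimate holds at $z=0$, where the fraction equals $(g-g_B)\mathcal G_w(0)-\mathcal G_w'(0)$.
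\end{proof}

\section{The first moment and nonvanishing}

\subsection{The first moment}
To obtain the mean over all smooth curves we have to remove the inertness condition. For this we show that very large central values are rare.

\begin{lem}\label{large}
For every $\eps>0$ there is a $c_\eps>0$ such that, for large $d$, the proportion of smooth $C_a$ with $L_a(u_0)>e^{\eps d/\log d}$ is at most $e^{-c_\eps d}$.
\end{lem}
\begin{proof}
Take $X=\lceil A\log d\rceil$ and $k=2\lfloor d/(4X)\rfloor$. If the constant $A$ is large and $U(a)\le k$, then $L_a(u_0)\le e^{\eps d/\log d}$ by \eqref{major}. Expanding the power and using \eqref{RR}, we get $\E_DU^k=\E U^k$. Put $t=d^{1/4}$. On $\Omega$ the $U_v$ are independent, so Hoeffding's lemma gives $\E e^{\pm tU}\le\exp(Ct^2\log X)=e^{o(d)}$. Therefore the proportion of $a\in\A_D$ with $U(a)>k$ is at most
$$k^{-k}\,\E U^k\le k^{-k}k!\,t^{-k}\,\E\big[e^{tU}+e^{-tU}\big]\le e^{-d/(8A)+o(d)}.\qedhere$$
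\end{proof}

\begin{thm}\label{moment}
Let $q$, $B$ and $n\ge2$ be arbitrary, and let $c_1>0$ and $c_0$ be given by \eqref{c1}. There is a $c>0$ such that, for all line bundles $\cL$ of large degree $d$, the mean of $L_a(q^{-1/2})$ over the smooth spectral curves is
$$c_1g+c_0+O\big(e^{-cd/\log d}\big).$$
\end{thm}
\begin{proof}
Choose a set $T$ of $\gg d/\log d$ places different from $\infty$, of total degree at most $\eta d$. Let $\iota_v$ be the characteristic function of the inert polynomials in $\Omega_v$, and put $w_1:=\prod_{v\in T}(1-\iota_v)$. Then Theorem \ref{twisted} applies to $1-w_1$.

Uniformly in $v$ we have $c\le\<\iota_v\>\le1$ and $\<\iota_v\>'\ll1$. As $\<w_1\>_u=\prod_{v\in T}(1-\<\iota_v\>_u)$, both $\<w_1\>$ and $\<w_1\>'$ are $O(e^{-cd/\log d})$. So $\E_D^*[(1-w_1)L_a(u_0)]$ satisfies the asserted formula.

By \eqref{RR} we have $\E_D^*w_1\ll(1-\frac1{2n})^{\#T}\le e^{-c'd/\log d}$ for some $c'>0$. Lemma \ref{large} with $\eps=c'/2$, together with \eqref{lind} for the exceptional curves, gives $\E_D^*[w_1L_a(u_0)]\ll e^{-c'd/(2\log d)}$.
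\end{proof}

\subsection{Nonvanishing}

\begin{thm}\label{nonvan}
Let $q$, $B$ and $n\ge2$ be arbitrary. Let $S$ be a finite set of places. For $v\in S$ let $E_v$ be an \'etale $F_v$-algebra of degree $n$ whose ring of integers is generated over $\oo_v$ by one element. There is a $c>0$, depending on these data, such that for all $\cL$ of large degree at least $c\cdot\#\A_D$ of the $a\in\A_D$ have the following properties.
\begin{enumerate}
\item $C_a$ is smooth, and $f_a$ is separable with Galois group $S_n$.
\item $F_v[y]/(f_a)\simeq E_v$ for all $v\in S$.
\item $L_a(q^{-1/2})\ne0$.
\end{enumerate}
\end{thm}
\begin{proof}
We add to $S$ three places $v\ne\infty$ with $q_v\ge n$. At them we prescribe the unramified algebras of cycle types $(n)$, $(n-1,1)$ and $(2,1^{n-2})$. This forces the Galois group to be $S_n$. By Krasner's lemma, for each $v\in S$ there is a congruence class in $\Omega_v$ on which $\oo_v[y]/(f)$ is the ring of integers of $E_v$. The characteristic function $w_0$ of the product of these classes is an elliptic weight of fixed level. From now on constants may depend on $w_0$.

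\emph{The mollifier.} We will choose first a large integer $A$ and then a small $\eps>0$. Put $X:=\lfloor\eps d\rfloor$, and let $\cP$ be the set of places of degree less than $X$. For $0\le j<\log_2X$ put
$$\cP_j:=\{v:X/2^{j+1}\le\deg v<X/2^j\},\qquad V_j:=\sum_{v\in\cP_j}U_v,\qquad\ell_j:=2(A+j).$$
Then $U=\sum_jV_j$. The polynomial $\exp_\ell(t):=\sum_{i\le\ell}t^i/i!$ is positive on $\mathbb R$ for even $\ell$, and $|\exp_\ell(t)-e^t|\le2^{-\ell}e^{2|t|}$. We define
$$\vartheta:=\sum_j\Big(\frac{10V_j}{\ell_j}\Big)^2,\qquad w:=w_0\,(1-\vartheta)\prod_j\exp_{\ell_j}(-V_j).$$
Thus $w=w_0e^{-U}\psi$, where
$$\psi=(1-\vartheta)\prod_j(1+r_j),\qquad1+r_j>0,\qquad|r_j|\le2^{-\ell_j}e^{3|V_j|}.$$
If $\psi>0$, then $|V_j|<\ell_j/10$ and hence $|r_j|\le e^{-\ell_j/3}$ for all $j$. So $\psi\le2$ everywhere, if $A$ is large. Both inequalities in \eqref{major} now give
\begin{equation}\label{onesided}
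w(a)L_a(u_0)\le2e^{2g/X}w_0(a)
\end{equation}
for every smooth $C_a$. The left side vanishes when $L_a(u_0)=0$, and $g/X$ is bounded in terms of $\eps$. It therefore suffices to show that $\E_D^*[wL_a(u_0)]$ is bounded below by a positive constant.

We expand $w$ into $w_0$ times monomials in the $U_v$. Each monomial has degree at most $\ell_j+2$ in the variables from $\cP_j$. So its level has degree at most
$$O(1)+\sum_j(\ell_j+2)X/2^j=O_A(X).$$
The sum of the maximum moduli of all the terms is at most $\prod_j(Cq^{X/2^j})^{\ell_j+2}=q^{O_A(X)}$. If $\eps$ is small in terms of $A$, we can apply Theorem \ref{twisted} to each term, and we obtain
\begin{equation}\label{moll}
\E_D^*[wL_a(u_0)]=(c_1g+c_0)\<w\>-c_1\<w\>'+o(1).
\end{equation}

\emph{The size of the main term.} The constants below do not depend on $A$ or $\eps$. Put $m:=\<w_0e^{-U}\>$. This is a product over $v\in\cP$. The factors for $v\in S$ are bounded below, and the others are $\E^*[L_v(u_0)e^{-U_v}]/\Lambda_v(u_0)$. From $1-b_k\le2k/X$ and $\E^*\chi_{v,1}\ll q_v^{-2}$ we get
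$$\E^*\big[\log L_v(u_0)-U_v\big]\ll\frac{\deg v}{Xq_v}.$$
The sum of these bounds over $\cP$ is $O(1)$, and $\prod_{v\in\cP}\Lambda_v(u_0)\ll X$ by Lemma \ref{euler}. So Jensen's inequality gives $m\gg1/X$.

Let $\mu$ be the probability measure with mean $\E_\mu\phi:=\<\phi\,w_0e^{-U}\>/m$. It is a product measure. Its factor at $v$ has total variation distance $O(q_v^{-1/2})$ from the Haar measure, and the same is true for $\<\cdot\>$. Hence $\E_\mu U_v\ll q_v^{-1}$. As $\sum_{v\in\cP_j}q_v^{-1}\ll1$, Hoeffding's lemma gives $\E_\mu e^{12|V_j|}\ll1$. In $L^4(\mu)$ we therefore have
$$\|r_j\|_4\ll2^{-\ell_j},\qquad\|\vartheta\|_4\ll\sum_j\ell_j^{-2}\ll1/A .$$
The $r_j$ are independent, so $\|\prod(1+r_j)-1\|_4\le\prod(1+\|r_j\|_4)-1$. We now fix $A$ so large that $\|\psi-1\|_2\le1/2$. Then
$$\<w\>=m\,\E_\mu\psi\ge m/2 .$$

Finally let $T_v$ be the value of $u\frac d{du}\log L_v(u)$ at $u_0$, so that $\|T_v\|\ll q_v^{-1/2}\deg v$. Put $\Theta:=\sum_{v\in\cP}(T_v-\<T_v\>)$. Differentiating the definition of $\<w\>_u$ gives $\<w\>'=\<w\Theta\>=m\,\E_\mu[\psi\Theta]$. Under $\mu$ the mean of $\Theta$ is $\ll\sum_{v\in\cP}q_v^{-1}\deg v\ll X$, and its variance is $\ll\sum_{v\in\cP}q_v^{-1}(\deg v)^2\ll X^2$. By Cauchy--Schwarz, $|\<w\>'|\le CmX$.

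So \eqref{moll} is at least $c_1m(g/3-CX)-o(1)$. For small $\eps$ this is $\gg g/X\gg1$.
\end{proof}

\begin{rem}
\begin{enumerate}
\item The condition on $E_v$ is necessary, because a smooth $C_a$ is given over $\oo_v$ by one equation.
\item The theorem also gives a positive proportion of isomorphism classes of smooth spectral covers. Indeed $H^0(C_a,\pi^*\cL)=H^0(B,\cL)\oplus\F_qy$. So two such covers are isomorphic over $B$ exactly if they differ by a substitution $y\mapsto\gamma y+b$, and the stabilizers in this group have order at most $n$.
\end{enumerate}
\end{rem}

\section{Examples}

\subsection{Double and triple covers}
For $n=2$ there are only two partitions, so the formula of Proposition \ref{all} holds with no error term. A regular $f\in\Omega_v$ is ramified with probability $1/(q_v+1)$, and it is split or inert with equal probabilities. Hence
$$\Lambda_v(u)=\frac1{q_v+1}\Big(1+\frac{q_v}{1-u_v^2}\Big),\qquad
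c_1=\frac{h_B\,q^{1-g_B}}{q-1}\prod_v\Big(1-\frac1{q_v(q_v+1)}\Big).$$
These are the Euler factors found in \cite{AK} for $B=\mathbb P^1$.

For $n=3$ there is one more partition, with $\rho_{(2,1)}=qu^3$. Let $w$ be elliptic, and let $D$ vary by multiples of $\infty$ in the range of Theorem \ref{rec}. Then there is a rational function $\gamma_w$ such that
$$\E_D[wZ_a(u)]=M_w(u)+(qu^2)^{g-1}M_w(1/(qu))+\gamma_w(u)\,(qu^3)^d .$$

\subsection{Constant elliptic curves}
Let $q$ be a square, and let $E/\F_q$ be a supersingular elliptic curve whose Frobenius is multiplication by $\sqrt q$. By Tate's theorem on homomorphisms of abelian varieties, the rank of $E$ over $\F_q(C_a)$ exceeds its rank over $F$ by twice the order of vanishing of $L_a$ at $q^{-1/2}$. So Theorem \ref{nonvan} shows that, for every $n$, the rank of $E$ does not grow in a positive proportion of the smooth spectral $S_n$-covers of $B$.

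\end{document}
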